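\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dn}{^{\downarrow}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Doubly Logarithmic Speed Meets All Deadlines\\ on Unrelated Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jobs with deadlines arrive over time and may be preempted and migrated. How much faster must the machines of an online scheduler be if it is to complete every feasible instance? On identical machines, speed $2$ has long been known to suffice. We show that on $m$ unrelated machines the answer is $\Theta(\log\log m)$, whatever the number and the sizes of the jobs. Under restricted assignment, $\Theta(\log\log m)$ copies of each machine are necessary and sufficient, with no extra speed at all. The upper bounds rest on a sensitivity property, akin to the one that makes \emph{matroids} immune to the Braess paradox, which we turn into a maximal inequality. Without this property, speed $\Omega(\sqrt m)$ can be necessary.
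\end{abstract}

\section{Introduction.}

In deadline scheduling, every job has a release date, a deadline and an amount of work. If jobs may be preempted and moved between machines, feasibility can be decided offline by linear programming (cf.~Lawler and Labetoulle~\cite{LL}). An \emph{online} scheduler learns of a job only at its release date, and already on two machines it cannot complete every feasible instance (Dertouzos and Mok~\cite{DM}). Phillips, Stein, Torng and Wein~\cite{PSTW} therefore asked how many extra resources make up for not knowing the future. They considered two kinds: faster machines and more machines.

Most work on their question concerns identical machines. In many systems, however, a job can run only on some of the machines (\emph{restricted assignment}), or progresses at a different rate on each of them (\emph{unrelated machines}). This paper answers the question for these models.

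\subsection{The Cost of Hindsight.}
Consider two machines. Each has a private job of size $1$ with window $[0,2)$. A third job of size $1$ has window $[0,1)$ and can use either machine. By time $1$, one machine has done at least half of the third job. On that machine we now release a private job of size $1$ with window $[1,2)$. The machine must perform $5/2$ units of work in two units of time, so it needs speed $5/4$. In hindsight unit speed suffices, because the third job could have run entirely on the other machine.

Migration does not undo the mistake, since the work has already been done. The issue is how far such mistakes can accumulate when windows of many different lengths are nested.

\subsection{Our Results and Techniques.}
Logarithms are to base $2$. All our algorithms are deterministic.

\paragraph{Extra Speed.}
Our main result determines the required speed up to a constant factor.
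\begin{framed}
On $m$ unrelated machines, speed $\Theta(\log\log m)$ is necessary and sufficient for an online algorithm to meet all deadlines of every feasible instance. The lower bound holds under restricted assignment and for randomized algorithms.
\end{framed}
Our focus on matroids follows the work of Fujishige, Goemans, Harks, Peis and Zenklusen~\cite{FGHPZ} on the Braess paradox. Their key observation is that optima over polymatroids respond \emph{monotonically} to changes in the data. We use a related property, submodularity of the support function of the polytope of feasible processing rates, with prices that vary in time. It yields a vector-valued version of the Hardy--Littlewood maximal inequality (Lemma~\ref{lem:max}).

By duality, it follows that an offline schedule can be \emph{smoothed}: with $O(k)$ times the capacity, each job runs at a fixed rate, up to a shortfall of a $2^{-k}$ fraction of its window (Lemma~\ref{lem:smooth}). We then give an online algorithm that tolerates a shortfall $O(\log m)$ times larger than that of a smooth schedule (Proposition~\ref{prop:online}). The two factors cancel at $k=\log\log m+O(1)$.

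\paragraph{Extra Machines.}
Additional machines are weaker than additional speed, because they do not help a job that has no time to spare. Nevertheless, the same bound holds.
\begin{framed}
Under restricted assignment on $m$ machines, $\Theta(\log\log m)$ unit-speed copies of each machine are necessary and sufficient. For any matroid of rank $m$ with $N$ job types, $O(\log\log m+\log^*N)$ copies suffice.
\end{framed}
Some structure is indispensable. If the sets of jobs that can run together form an arbitrary set system with sets of size at most $m$, then speed $\Omega(\sqrt m)$ may be required (Proposition~\ref{prop:general}).

\subsection{Related Literature.}
On identical machines, Earliest Deadline First succeeds with speed $2-1/m$~\cite{PSTW}; see Anand, Garg and Megow~\cite{AGM} for improvements. Without extra speed, Chen, Megow and Schewior~\cite{CMS} showed that $O(\log m)$ copies of each machine suffice. Azar and Cohen~\cite{AC} improved this to $O(\log m/\log\log m)$, and Im, Moseley, Pruhs and Stein~\cite{IMPS} to $O(\log\log m)$. Our second result extends the last bound to restricted assignment and shows that it is optimal there. Our lower bound says nothing about identical machines.

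The closest work on heterogeneous machines is that of Anand, Bringmann, Friedrich, Garg and Kumar~\cite{ABFGK}. They study maximum weighted flow time, which is closely tied to meeting deadlines. They obtain constant guarantees on related machines. For restricted assignment without migration, they show that no constant speed gives a constant competitive ratio. Offline, Devanur and Kulkarni~\cite{DK} compute non-migratory schedules on unrelated machines with constant speed; see Megow and Zondervan~\cite{MZ} for recent work on the power of migration. For the online problem on unrelated machines, speed $m$ suffices trivially: run one job at a time, in deadline order, on its fastest machine. We know of no earlier $o(m)$ bound that is independent of the jobs.

Scheduling over a polytope of rates was introduced by Im, Kulkarni and Munagala~\cite{IKM}, who used a related monotonicity property for total flow time; see J\"ager, Lindermayr and Zondervan~\cite{JLZ} for the current state. Monotone prices in matroid markets also underlie the recourse bound of Buchbinder et al.~\cite{BGHKS}.

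Several of our tools adapt earlier ideas. Lemma~\ref{lem:smooth} generalizes the bounds of~\cite{CMS,IMPS} on the cost of reducing laxities on identical machines. Exponential weights are standard in online load balancing (Aspnes et al.~\cite{AAFPW}); the point of Proposition~\ref{prop:online} is to initialize them so that the number of jobs plays no role. Section~\ref{sec:copies} groups jobs by relative laxity as in~\cite{IMPS}, and Lemma~\ref{lem:tight} refines the budget algorithm of~\cite{CMS}. Our lower bound follows the inductive plan of~\cite{ABFGK}: replicate an instance on groups of machines with one machine to spare, and continue on the most loaded ones. What we add there is a version that allows migration and has the exact growth rate.

\section{Deadline Scheduling over Polytopes.}

An \emph{instance} consists of a finite set $J$ of jobs and a down-closed polytope $P\subseteq\R^J_{\ge0}$ of feasible rate vectors. Job $j$ has a size $p_j>0$ and a window $I_j=[r_j,d_j)$ with integer endpoints. We measure the work of each job in units of its top rate, so that $\max\{x_j\mid x\in P\}=1$ for all $j$. The instance has \emph{width at most $m$} if $\sum_jx_j\le m$ for all $x\in P$.

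A \emph{schedule} is a step function $x:\R\to\R_{\geq 0}^J$ with $x_j(t)=0$ for $t\notin I_j$. It \emph{completes} $j$ if $\int x_j\ge p_j$, and it has \emph{speed} $s$ if $x(t)\in sP$ for all $t$. An instance is \emph{feasible} if some schedule of speed $1$ completes all jobs.

An online algorithm knows $m$. At time $t$, it also knows the jobs released so far and the restriction of $P$ to them. Fractional rate vectors are realized by time sharing. This is possible online, since no job arrives between consecutive integers.

\subsection{Immune Polytopes.}
For $w\in\R_{\geq0}^J$ let
\[\varphi(w):=\max\{\langle w,x\rangle\mid x\in P\}.\]
This function is nondecreasing. We write $\vee$ and $\wedge$ for the componentwise maximum and minimum.

\begin{definition}
The polytope $P$ is \emph{immune} if
\[\varphi(v\vee w)+\varphi(v\wedge w)\le\varphi(v)+\varphi(w)\qquad\text{for all }v,w\in\R^J_{\geq0}.\]
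\end{definition}
Immunity is preserved when coordinates are rescaled or deleted.

\begin{example}[Polymatroids]
Let $P$ be the polymatroid of a normalized, monotone, submodular function $f$. The greedy algorithm gives $\varphi(w)=\int_0^\infty f(\{j\mid w_j>\theta\})\,d\theta$ (see~\cite{Sch}), so $P$ is immune. This covers all matroids. Restricted assignment is the case of a transversal matroid.
\end{example}

\begin{example}[Unrelated machines with parallel processing]\label{ex:par}
Suppose machine $i\in\{1,\dots,m\}$ processes job $j$ at rate $s_{ij}$, and a job may use several machines at once. Then $\varphi(w)=\sum_i\max_js_{ij}w_j$. Each summand is submodular, so $P$ is immune. After rate $j$ is divided by $\sum_is_{ij}$, the width is at most $m$.
\end{example}

\begin{remark}
The name refers to~\cite{FGHPZ}. There, lowering cost functions is shown never to raise an equilibrium cost over a polymatroid, and this property characterizes matroids. Our definition expresses a related property through optimal values. Where $\varphi$ is differentiable, $\partial\varphi/\partial w_j$ is the optimal rate of $j$, and immunity says that favouring other jobs never speeds up $j$. A down-closed set system has an immune convex hull exactly if it is a matroid, since on $0/1$ vectors $\varphi$ is the rank function. We use the definition directly and do not invoke the theorems of~\cite{FGHPZ}.
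\end{remark}

\subsection{Heights and Deficits.}
In a feasible instance $p_j\le|I_j|$. Define the \emph{height}, the \emph{slack} and the \emph{relative slack} of job $j$ by
\[h_j:=\min\Big\{1,\frac{2p_j}{|I_j|}\Big\},\qquad \ell_j:=|I_j|-\frac{p_j}{h_j},\qquad \rho_j:=\frac{\ell_j}{|I_j|}\le\frac12 .\]
If $h_j=1$, then $\ell_j$ is the usual laxity. Otherwise $\rho_j=1/2$. A schedule $x$ is \emph{capped} if $x_j(t)\le h_j$ throughout. The \emph{deficit} of $j$ in a capped schedule is
\[\Delta_j(x):=\int_{I_j}\big(1-x_j(t)/h_j\big)\,dt .\]
Job $j$ is completed if and only if $\Delta_j(x)\le\ell_j$. The problem can now be stated as follows.
\begin{framed}
What is the least $s$ for which an online algorithm of speed $s$ completes every feasible instance of width at most $m$?
\end{framed}

\section{Meeting Deadlines with Extra Speed.}

\begin{framed}
\begin{theorem}\label{thm:speed}
There are online algorithms of speed $O(\log\log m)$ that complete
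\begin{enumerate}
\item[{\rm (I)}] every feasible instance with an immune polytope of width at most $m$, never running a job $j$ at a rate above $2p_j/|I_j|$;
\item[{\rm (II)}] every feasible instance on $m$ unrelated machines, where a job uses at most one machine at a time.
\end{enumerate}
\end{theorem}
\end{framed}

The proof has three steps. We first derive the smoothing lemma from immunity. We then show how to follow a smooth schedule online, which works for any polytope. Finally we combine the two.

\subsection{Proof of Theorem~\ref{thm:speed}: Smoothing an Offline Schedule.}
Throughout this subsection $P$ is immune.

\paragraph{A Sensitivity Result.}
Raising a price vector from $v$ to $v'$ increases $\varphi$. The next lemma says that the increase is smaller if prices have already been raised for other reasons. Part (ii) is an inequality of Shearer type.

\begin{lemma}\label{lem:sens}
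Let $0\le v\le v'$.
\begin{enumerate}
\item[{\rm (i)}] For all $w\ge0$ we have $\varphi(w\vee v')-\varphi(w\vee v)\le\varphi(v')-\varphi(v)$.
\item[{\rm (ii)}] Let $w\geq 0$ be a random vector with finitely many values. If $\Pr[w_j\ge v'_j]\ge\beta$ whenever $v'_j>v_j$, then
\[\mathbb E\big[\varphi(w\vee v')-\varphi(w\vee v)\big]\le(1-\beta)\big(\varphi(v')-\varphi(v)\big).\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), apply immunity to $w\vee v$ and $v'$. Their maximum is $w\vee v'$, and their minimum is at least $v$.

For (ii), pass from $v$ to $v'$ one coordinate at a time. Consider the step from $u$ to $u'$ that raises coordinate $j$. The difference $\varphi(w\vee u')-\varphi(w\vee u)$ is at most $\varphi(u')-\varphi(u)$ by (i), and it is zero if $w_j\ge v_j'$. Take expectations and sum over the steps.
\end{proof}

\paragraph{A Maximal Inequality.}
Let $w:\R\to\R^J_{\ge0}$ be a step function with bounded support, and let $0<\beta\le1$. Define $w^\beta_j(t)$ as the largest $\theta\ge0$ for which some bounded interval $I\ni t$ of positive length satisfies
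\[|\{t'\in I\mid w_j(t')\ge\theta\}|\ge\beta|I|.\]
Different jobs may use different intervals. For an interval $D$, let $3D$ be the concentric interval of three times the length.

\begin{lemma}\label{lem:max}
We have $\int\varphi(w^\beta(t))\,dt\le\frac{12}{\beta}\int\varphi(w(t))\,dt$.
\end{lemma}
\begin{proof}
Fix $n\geq1$ and consider the dyadic intervals $D$ with $2^{-n}\le|D|\le2^n$. Let $c_{D,j}$ be the largest value that $w_j$ reaches or exceeds on at least a $\beta/4$ fraction of $D$. Let $\hat D$ be the parent of $D$, and set
\[v_D:=c_D\vee v_{\hat D},\qquad g_D:=\varphi(v_D)-\varphi(v_{\hat D})\ge0,\]
where $v_{\hat D}:=0$ if $|D|=2^n$. Only finitely many $g_D$ are nonzero.

Put $F(D,v):=\int_D\big(\varphi(w(t)\vee v)-\varphi(v)\big)\,dt\ge0$. Lemma~\ref{lem:sens}(ii), applied to a uniformly random time in $D$, gives
\[F(D,v_{\hat D})-F(D,v_D)\ge\tfrac\beta4\,|D|\,g_D .\]
Since $F(D,v_D)$ is the sum of $F(D',v_D)$ over the two halves $D'$ of $D$, these inequalities telescope to
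\begin{equation}\label{eq:tele}
\sum_D|D|\,g_D\le\frac4\beta\int\varphi(w(t))\,dt .
\end{equation}

For a time $t$, let $u^n(t)$ be the componentwise maximum of the vectors $v_D$ with $t\in3D$. These intervals $D$ form a family that is closed under taking parents. Form the maximum by adding them in order of decreasing length. When $v_D$ is added, the current vector already dominates $v_{\hat D}$, so by Lemma~\ref{lem:sens}(i) the value of $\varphi$ grows by at most $g_D$. Hence $\varphi(u^n(t))\le\sum_{D:\,t\in3D}g_D$, and \eqref{eq:tele} yields
\[\int\varphi(u^n(t))\,dt\le\frac{12}\beta\int\varphi(w(t))\,dt .\]

Finally, let $I$ be an interval that attains $\theta=w_j^\beta(t)$. It meets at most two dyadic intervals of the length in $[|I|,2|I|)$. On one of them, say $D$, we have $w_j\ge\theta$ on a set of measure at least $\beta|I|/2\ge\beta|D|/4$, and $t\in I\subseteq3D$. Thus $w^\beta(t)\le u^n(t)$ for all large $n$. Fatou's lemma completes the proof.
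\end{proof}

\paragraph{From Prices to Schedules.}
For a function $f$ on $I_j$ with finitely many values, let $f\dn$ be its nonincreasing rearrangement. That is, for $0<\sigma\le|I_j|$, the value $f\dn(\sigma)$ is the largest $\theta$ such that $f\ge\theta$ on a subset of $I_j$ of measure at least $\sigma$.

\begin{lemma}\label{lem:band}
If the instance is feasible, then for all $w$ and $\beta$ as above
\[\sum_jS_j(\beta)\le12\int\varphi(w(t))\,dt,\qquad\text{where}\quad S_j(\beta):=\int_{\beta(|I_j|-p_j)}^{\beta|I_j|}w_j\dn(\sigma)\,d\sigma .\]
\end{lemma}
\begin{proof}
We first show that $(w_j^\beta)\dn(\sigma)\ge w_j\dn(\beta\sigma)$. Let $\theta=w_j\dn(\beta\sigma)$ and $T=\{t\in I_j\mid w_j(t)\ge\theta\}$, so that $|T|\ge\beta\sigma$. Start with the finitely many intervals that make up $T$. Continuously enlarge, within $I_j$, any interval in which $T$ has density above $\beta$, and merge intervals that touch. All densities remain at least $\beta$. The process ends with $I_j$ itself or with disjoint intervals of density exactly $\beta$. So $w_j^\beta\ge\theta$ on a subset of $I_j$ of measure at least $\min\{|I_j|,|T|/\beta\}\ge\sigma$, as claimed.

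Let $x$ be a schedule of speed $1$ that completes all jobs. Since $0\le x_j\le1$ and $\int_{I_j}x_j\ge p_j$,
\[\int x_jw_j^\beta\ \ge\ \int_{|I_j|-p_j}^{|I_j|}(w_j^\beta)\dn(\sigma)\,d\sigma\ \ge\ \int_{|I_j|-p_j}^{|I_j|}w_j\dn(\beta\sigma)\,d\sigma=\frac{S_j(\beta)}\beta .\]
The left-hand sides sum to at most $\int\varphi(w^\beta(t))\,dt$. Now apply Lemma~\ref{lem:max}.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $0<\rho\le1/2$ and let $k\ge1$ be an integer. If the instance is feasible and $\rho_j\le\rho$ for all $j$, then there is a capped schedule $y$ of speed $C=24(k+2)$ with $\Delta_j(y)\le\rho^k\ell_j$ for all $j$.
\end{lemma}
\begin{proof}
Put $\lambda_j=\rho^k\ell_j$. Consider the capped schedules of speed $C$ that are constant between consecutive integers. They form a polytope. If none of them has the required deficits, then by separation there is $\theta\in\R^J_{\ge0}$ such that all of them satisfy
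\begin{equation}\label{eq:sep}
\sum_j\theta_jh_j\big(\Delta_j(y)-\lambda_j\big)>0 .
\end{equation}
Let $H_j(t)=h_j$ for $t\in I_j$ and $H_j(t)=0$ otherwise. Choose $y(t)$ to maximize $\langle\theta,y(t)\rangle$ subject to $y(t)\in CP$ and $y(t)\le H(t)$. By linear programming duality, and because $P$ is down-closed, the maximum equals
\[\min_{0\le w\le\theta}\big\{C\varphi(w)+\langle\theta-w,H(t)\rangle\big\}.\]
Let $w(t)$ be a minimizer, chosen constant between consecutive integers and zero when $H(t)=0$. Then $\langle\theta,H(t)-y(t)\rangle=\langle w(t),H(t)\rangle-C\varphi(w(t))$. Integrating, and using \eqref{eq:sep} and $w_j\le\theta_j$, we obtain
\begin{equation}\label{eq:viol}
C\int\varphi(w(t))\,dt<\sum_jh_j\Big(\int_{I_j}w_j-\theta_j\lambda_j\Big)\le\sum_jh_j\int_{\lambda_j}^{|I_j|}w_j\dn(\sigma)\,d\sigma .
\end{equation}

We claim that the $j$-th summand on the right is at most $2\sum_{i=0}^{k+1}S_j(\rho^i)$.

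If $h_j=1$, then $S_j(\rho^i)$ is the integral of $w_j\dn$ over $[\rho^i\ell_j,\rho^i|I_j|]$. As $\ell_j\le\rho|I_j|$, these intervals cover $[\lambda_j,|I_j|]$ for $i=0,\dots,k$.

If $h_j<1$, then $\rho=\rho_j=1/2$ and $\lambda_j=2^{-k-1}|I_j|$. For $\beta=2^{-i}$ with $i=1,\dots,k+1$, monotonicity of $w_j\dn$ gives
\[h_j\int_{\beta|I_j|}^{2\beta|I_j|}w_j\dn(\sigma)\,d\sigma\le2\beta p_j\,w_j\dn(\beta|I_j|)\le2S_j(\beta),\]
and these ranges of integration again cover $[\lambda_j,|I_j|]$.

By the claim and Lemma~\ref{lem:band}, the right-hand side of \eqref{eq:viol} is at most $24(k+2)\int\varphi(w(t))\,dt$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:speed}: Following a Smooth Schedule Online.}

\begin{proposition}\label{prop:online}
Let $A\ge2$ be an integer with $m\le2^A$, let $K=1024A$, and let $C\ge1$. There is an online algorithm that produces a capped schedule of speed $2C$ and completes every feasible instance of width at most $m$ with the following properties:
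\begin{enumerate}
\item[{\rm (a)}] $\rho_j\ge2^{-A}$ for all $j$;
\item[{\rm (b)}] some capped schedule $y$ of speed $C$ has $\Delta_j(y)\le\ell_j/K$ for all $j$.
\end{enumerate}
\end{proposition}
The algorithm does not know $y$. It gives every job a weight that grows exponentially with its deficit. A short job starts with a small fraction of the total weight of the long jobs around it. This is low enough that it does little harm to them, and high enough that it can overtake them in time.

\paragraph{Cells and Tasks.}
Let $G=2^AK$. For $b\in\mathbb Z$, the \emph{cells of level $b$} are the intervals $[iG^b,(i+1)G^b)$ with $i\in\mathbb Z$. Job $j$ has level $b$ if $G^{b-1}<|I_j|\le G^b$. We schedule the even and the odd levels separately, each at speed $C$. From now on, all jobs and cells under consideration have levels of one parity, except where stated.

For a job $j$ of level $b$, shrink $I_j$ to the union of the cells of level $b-2$ that it contains. By (a), this removes a length of at most
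\[2G^{b-2}\le2|I_j|/G\le2\ell_j/K\le\ell_j/2.\]
Cut the rest at the boundaries of the cells of level $b$. This gives at most two \emph{tasks}. A task $a$ has a window $W_a$ inside one cell $Q_a$ of level $b$, and it inherits the level, height $h_a$ and slack $\ell_a$ of its job. It suffices to keep the deficit of every task $a$ on $W_a$ at most $\ell_a/4$.

Let $Q$ be a cell. A task whose window meets $Q$ belongs to one of two sets. The set $\out(Q)$ consists of the tasks of higher level; their windows contain $Q$. The set $\inn(Q)$ consists of the others; they satisfy $Q_a\subseteq Q$.

Put $q_a:=4\ell_a/K$ and $z_a:=h_aq_a$. By (a),
\begin{equation}\label{eq:sizes}
|W_a|\le Gq_a/4,\qquad\text{and}\qquad |Q|\le q_a\ \text{ if }a\in\out(Q).
\end{equation}
Moreover, every interval $W$ satisfies
\begin{equation}\label{eq:vol}
\sum_{a:\,Q_a\subseteq W}z_a\le3m|W| .
\end{equation}
Indeed, the tasks of job $j$ contribute at most $8h_j\ell_j/K\le p_j$. If $j$ contributes at all, then $I_j$ meets $W$ and $|I_j|\le|W|$, so $I_j\subseteq3W$. By feasibility, such jobs have total size at most $3m|W|$.

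\paragraph{The Algorithm.}
Let $\Delta_a(t)$ be the deficit that task $a$ has accumulated by time $t$. For a cell $Q$ that starts at time $t_Q$, and for a task $a$, define
\[\mu(Q):=1+\sum_{a'\in\out(Q)}h_{a'}w_{a'}(t_Q),\qquad w_a^0:=\frac{\mu(Q_a)}{3mG},\qquad w_a(t):=w_a^0\,2^{\lfloor\Delta_a(t)/q_a\rfloor}.\]
These quantities are defined by recursion on time and on decreasing level, and they are known when they are needed. At time $t$, the algorithm considers the tasks with $t\in W_a$, which belong to distinct jobs. It chooses rates $x(t)\in CP$ with $x_a(t)\le h_a$ that maximize $\sum_aw_a(t)x_a(t)$. The rates are recomputed only when a window starts or ends or a weight doubles, which happens finitely often.

\paragraph{The Analysis.}
Let $w_a^*$ be the final weight of $a$, and let $B(t):=\sum_{a:\,t\in W_a}h_aw_a(t)$.

\begin{lemma}\label{lem:local}
Every cell $Q$ satisfies $\int_QB(t)\,dt\le2G\mu(Q)|Q|$.
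\end{lemma}
\begin{proof}
Write $\mu=\mu(Q)$ and $Z=\sum_{a\in\inn(Q)}z_aw_a^*$. By \eqref{eq:sizes}, the weight of a task in $\out(Q)$ at most doubles during $Q$. Hence
\begin{equation}\label{eq:outer}
1+\sum_{a\in\out(Q)}h_aw_a(t)\le2\mu\qquad\text{for all }t\in Q .
\end{equation}

We first bound the initial weights. For $a\in\inn(Q)$, every task in $\out(Q_a)$ either lies in $\out(Q)$ or is a task $a'\in\inn(Q)$ with $Q_a\subseteq W_{a'}$. Using \eqref{eq:outer}, \eqref{eq:vol} and \eqref{eq:sizes}, we get
\begin{equation}\label{eq:init}
\sum_{a\in\inn(Q)}z_aw_a^0\le\frac1{3mG}\Big(2\mu\cdot3m|Q|+\sum_{a'\in\inn(Q)}h_{a'}w^*_{a'}\cdot3m|W_{a'}|\Big)\le\mu|Q|+\frac Z4 .
\end{equation}

Next we compare with $y$. At each time, the algorithm could have chosen the rates of $y$. Therefore
\[\sum_{a:\,t\in W_a}w_a(t)\big(h_a-x_a(t)\big)\le\sum_{a:\,t\in W_a}w_a(t)\big(h_a-y_a(t)\big).\]
Integrate this over $Q$. On the left, all terms are nonnegative. A task $a\in\inn(Q)$ contributes $h_a\int w_a\,d\Delta_a$, which is at least $z_a(w_a^*-w_a^0)$ by summing a geometric series. On the right, such a task contributes at most $h_aw_a^*\ell_a/K=z_aw_a^*/4$ by (b), and $\out(Q)$ contributes at most $2\mu|Q|$. Together with \eqref{eq:init}, this gives
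\[Z\le\mu|Q|+\frac Z4+\frac Z4+2\mu|Q|,\]
so $Z\le6\mu|Q|$. Finally, by \eqref{eq:outer} and \eqref{eq:sizes},
\[\int_QB(t)\,dt\le2\mu|Q|+\frac G4Z\le2G\mu|Q| .\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:online}]
Suppose $x_a(t)<h_a$ at a time $t\in W_a$. The unit vector $\chi_a$ of the job of $a$ lies in $P$, so $(1-\varepsilon)x(t)+\varepsilon C\chi_a$ is an admissible choice for small $\varepsilon>0$. By optimality, $Cw_a(t)\le\langle w(t),x(t)\rangle\le B(t)$. Thus $a$ accumulates deficit only while $B(t)\ge w_a(t)$.

Once the deficit of $a$ reaches $32Aq_a=\ell_a/8$, its weight is at least $2^{32A}\mu(Q_a)/(3mG)$. By Lemma~\ref{lem:local} and Markov's inequality, $B$ is this large on a subset of $Q_a$ of measure at most $6mG^2|Q_a|\,2^{-32A}$. We have $m\le2^A$, $|Q_a|\le G2^A\ell_a$ and $G\le2^{2A+10}$. So this measure is at most $2^{33-24A}\ell_a\le\ell_a/8$, and the total deficit of $a$ is at most $\ell_a/4$.
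\end{proof}

\subsection{Proof of Theorem~\ref{thm:speed}: (I) and (II).}
For (I), halve all sizes. Then $\rho_j=1/2$ for every job, and its height is $p_j/|I_j|$ in terms of the original size. Let
\[A=\max\{2,\lceil\log m\rceil\},\qquad k=\lceil\log(1024A)\rceil,\qquad C=24(k+2).\]
Lemma~\ref{lem:smooth} with $\rho=1/2$ provides property (b) of Proposition~\ref{prop:online}. Run that algorithm and double all rates. This completes the original jobs at speed $4C=96\log\log m+O(1)$, with rates at most $2p_j/|I_j|$.

For (II), let $s_{ij}$ be the rate of job $j$ on machine $i$, and let $\delta_j=p_j/|I_j|$. When $j$ is released, forbid it on all machines with $s_{ij}<\delta_j/2$. A feasible schedule uses one machine per job at a time, so it does at most $p_j/2$ work of $j$ on forbidden machines. Hence the jobs with sizes $p_j/2$ are feasible for the polytope of Example~\ref{ex:par} on the remaining pairs.

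Apply (I) to this instance, say with speed $s\ge2$, and double all rates. This completes the original jobs. At each time we obtain numbers $u_{ij}\ge0$ on the allowed pairs with
\[x_j=\sum_is_{ij}u_{ij}\le2\delta_j\qquad\text{and}\qquad\sum_ju_{ij}\le2s .\]
Since $s_{ij}\ge\delta_j/2$, also $\sum_iu_{ij}\le4\le2s$. Thus $u/(2s)$ is doubly substochastic, and hence a convex combination of matchings. Time sharing between these matchings on machines of speed $2s$ realizes the rates $x$. \qed

\section{Meeting Deadlines with Extra Machines.}\label{sec:copies}

Now let $P$ be the independence polytope of a loopless matroid on $J$ of rank at most $m$. With \emph{$C$ copies}, the algorithm may at any time run a union of $C$ independent sets, each job at unit rate. Call such a union \emph{$C$-independent}. We use two consequences of the matroid union theorem (see~\cite[Chapter~42]{Sch}). A set $X$ is $C$-independent if and only if $|U|\le C\rk(U)$ for all $U\subseteq X$. The convex hull of the $C$-independent sets is $CP\cap[0,1]^J$. In particular, for integer $C$, a capped schedule of speed $C$ can be run on $C$ copies.

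The matroid has \emph{$N$ types} if every job arrives with one of $N$ labels, and independence depends only on the multiset of labels. Under restricted assignment, the label is the set of eligible machines, so $N<2^m$.

\begin{framed}
\begin{theorem}\label{thm:copies}
For matroids of rank at most $m$ with $N$ types, there is an online algorithm that completes every feasible instance on $O(\log\log m+\log^*N)$ copies. Under restricted assignment, $O(\log\log m)$ copies suffice.
\end{theorem}
\end{framed}

Proposition~\ref{prop:online} needs a lower bound on the relative slack. Jobs with extremely small slack are handled by the following lemma.

\begin{lemma}\label{lem:tight}
Let $S=(N+1)^{72m}$ and $\rho=1/(100mS)$. Feasible instances with $0<\rho_j\le\rho$ for all $j$ can be completed online on $72$ copies.
\end{lemma}
\begin{proof}
All heights equal $1$. At time $t$, scan the jobs with $t\in I_j$ in order of nonincreasing release date, with a fixed rule for ties. The \emph{history} is the sequence of types of the jobs selected so far in the scan. Job $j$ has an account with initial balance $\ell_j/S$ for each history of length at most $72m$; there are at most $S$ such histories. If its account for the current history is positive, then $j$ waits and this account decreases at unit rate. Otherwise $j$ is selected and runs.

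The algorithm \emph{fails} if the selected set ceases to be $72$-independent. If it never fails, every job waits for at most $\ell_j$ and is completed. Suppose it first fails at time $t_0$, upon selecting $k$ jobs of types $\tau_1,\dots,\tau_k$.

A \emph{record} is a triple $(t;j_1,\dots,j_k;i)$ with the following properties. The jobs $j_1,\dots,j_k$ are distinct, are listed in scan order, and have types $\tau_1,\dots,\tau_k$. Their windows contain $t$. Moreover, $j_1,\dots,j_i$ are the first $i$ jobs selected at time $t$. The failure gives a record with $t=t_0$ and $i=k$.

Take a record and an index $l\le i$. The account of $j_l$ for $(\tau_1,\dots,\tau_{l-1})$ was emptied during a subset of $[r_{j_l},t]$ of measure $\ell_{j_l}/S$. At each time $t'$ in this subset, the scan selected jobs $j'_1,\dots,j'_{l-1}$ of these types before it reached $j_l$. The jobs $j_l,\dots,j_k$ were released no later than $j_l$ and their windows contain $t$, so their windows contain $t'$. Hence
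\[(t';\,j_1',\dots,j'_{l-1},j_l,\dots,j_k;\,l-1)\]
is again a record.

Generate all records obtainable in this way from the failure. Let $T$ be the set of their times and $X$ the set of their jobs. Then $T$ is a finite union of intervals. Every job of $X$ occurs in one of these records at a position $l\le i$. Therefore
\begin{equation}\label{eq:acc}
|T\cap I_j|\ge\ell_j/S\qquad\text{for all }j\in X .
\end{equation}

By Lemma~\ref{lem:smooth} with exponent $1$, there is a capped schedule $y$ of speed $72$ with $\Delta_j(y)\le\rho\ell_j$. Put $\Lambda=\sum_{j\in X}\ell_j>0$. At each $t\in T$, the jobs of a record are not $72$-independent. So they contain a set $U$ with $|U|\ge72\rk(U)+1$, and $\sum_{j\in U}(1-y_j(t))\ge1$. Integrating over $T$ gives $|T|\le\rho\Lambda$. With \eqref{eq:acc} and $\sum_jy_j(t)\le72m$, we conclude that
\[\frac\Lambda S\le\sum_{j\in X}|T\cap I_j|\le72m|T|+\rho\Lambda\le73m\rho\Lambda<\frac\Lambda S,\]
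a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:copies}]
Let $A_0=\max\{10,\lceil\log m\rceil\}$ and $A_i=2^{A_{i-1}}$. Let $i^*\geq1$ be the least index with $2^{A_{i^*}}\ge100m(N+1)^{72m}$. Since $A_1\ge m$, we have $i^*=O(1+\log^*N)$, and $i^*=O(1)$ if $N<2^m$. We divide the jobs into classes and give each class its own copies.
\begin{itemize}
\item Jobs with $\rho_j\ge2^{-A_0}$. Apply Lemma~\ref{lem:smooth} with $\rho=1/2$ and $k=\lceil\log(1024A_0)\rceil$, and Proposition~\ref{prop:online} with $A=A_0$. This takes $O(\log\log m)$ copies.
\item For $i=1,\dots,i^*$, jobs with $2^{-A_i}\le\rho_j<2^{-A_{i-1}}$. Apply Lemma~\ref{lem:smooth} with $\rho=2^{-A_{i-1}}$ and $k=2$. As $\rho^2\le1/(1024A_i)$, Proposition~\ref{prop:online} applies with $A=A_i$ and $C=96$. This takes $192$ copies for each $i$.
\item Jobs with $0<\rho_j<2^{-A_{i^*}}$. By Lemma~\ref{lem:tight}, $72$ copies suffice.
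\item Jobs with $\rho_j=0$. They run throughout their windows in every feasible schedule, so one copy suffices.\qedhere
\end{itemize}
\end{proof}

\section{Lower Bounds.}

We first show that Theorems~\ref{thm:speed} and~\ref{thm:copies} are tight for restricted assignment, and hence that Theorem~\ref{thm:speed} is tight for unrelated machines and for immune polytopes. In this section we use dyadic release dates and deadlines; scaling makes them integral.

\begin{framed}
\begin{theorem}\label{thm:lower}
Under restricted assignment on $m$ machines, every online algorithm that completes all feasible instances needs speed, or a number of copies, at least $(\frac12-o(1))\log\log m$. This also holds for randomized algorithms.
\end{theorem}
\end{framed}

For an integer $g\geq 2$, define $L_0=0$ and $L_{k+1}=(1-1/g)L_k+1/2$. Since $L_i\le i/2$, we have
\begin{equation}\label{eq:L}
L_k\ge\frac k2-\frac{k^2}{4g}.
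\end{equation}

\begin{proof}
Consider a game on the time interval $[0,1)$. At finitely many times, an adversary releases jobs, depending on the work done earlier. The scheduler must complete each job within its window on its eligible machines. It may do so at any rate and in parallel.

Let $m_0=1$ and $m_{k+1}=(gm_k)^2$. We construct a strategy $\Gamma_k$ on $m_k$ machines such that the resulting instance is feasible at unit speed, while the scheduler performs at least $L_k$ work on some machine. The strategy $\Gamma_0$ releases nothing.

A \emph{block} consists of $gm_k$ machines, divided into $m_k$ groups of size $g$. To play $\Gamma_k$ on a block, regard each group as one machine of $\Gamma_k$. Replace each job by $g-1$ copies, eligible on the corresponding groups. Report to $\Gamma_k$ the work done by the copies on each group, divided by $g-1$. At the end, some group has done at least $(g-1)L_k$ work on these jobs. So one of its machines, the \emph{winner} of the block, has done at least $(1-1/g)L_k$. Offline, $g-1$ machines of each group suffice, and we may choose them freely. In particular, there is a feasible schedule that never uses the winner.

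We describe $\Gamma_{k+1}$ on $[0,2)$ and then halve all times and sizes. Give each of the $(gm_k)^2$ machines a private job of size $1$ with window $[0,2)$. During $[0,1)$, divide the machines into $gm_k$ blocks and play $\Gamma_k$ on each. During $[1,2)$, play $\Gamma_k$ on the block formed by the $gm_k$ winners.

The instance is feasible. The winners of the first round run their private jobs during $[0,1)$, and all other machines run theirs during $[1,2)$. The winner of the second round has won both rounds and must also complete its private job. Its work is therefore at least $2(1-1/g)L_k+1=2L_{k+1}$, as required.

Take $g=k^2$. Then $L_k\ge k/2-1/4$ by \eqref{eq:L}, and $m_k=g^{2^{k+1}-2}$, so $\log\log m_k=(1+o(1))k$. Choose the largest $k$ with $m_k\le m$. Performing work $L_k$ in unit time requires speed, or a number of copies, at least $L_k$.

If a randomized algorithm always succeeds, its expected schedule is a deterministic scheduler for this game. The adversary can compute its play against that scheduler in advance, and the same bound follows.
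\end{proof}

Without immunity, the same recursion no longer needs many parallel blocks, and the required speed is far larger.

\begin{proposition}\label{prop:general}
Let $m\ge4$. Suppose $P$ may be the convex hull of any down-closed set system with sets of size at most $m$. Then every online algorithm that completes all feasible instances needs speed at least $\lfloor\sqrt m\rfloor/4$.
\end{proposition}
\begin{proof}
Let $\gamma(x)$ be the least $s$ with $x\in sP$. We construct a strategy on $[0,1)$ that uses sets of size at most $kg$, produces a feasible instance, and forces $\int_0^1\gamma(x(t))\,dt\ge L_k$. For $k=0$ it releases nothing.

For the step, we again work on $[0,2)$. Release jobs $a_1,\dots,a_g$ of size $1$ with window $[0,2)$. Play the previous strategy during $[0,1)$. Let $a_*$ be the job $a_i$ that has received the least work by time $1$. Play the previous strategy with new jobs during $[1,2)$. The allowed sets are the subsets of
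\begin{itemize}
\item $\{a_1,\dots,a_g\}$,
\item $F\cup\{a_i\}$, for any $i$ and any set $F$ allowed in the first play, and
\item $F\cup\{a_i\mid a_i\ne a_*\}$, for any set $F$ allowed in the second play.
\end{itemize}
The restriction to the jobs released before time $1$ does not depend on $a_*$. Offline, $a_*$ runs during $[0,1)$ and the other jobs $a_i$ run during $[1,2)$, so the instance is feasible.

Write $x(t)$ as a nonnegative combination of allowed sets with total weight $\gamma(x(t))$. For round $r\in\{1,2\}$, let $V_r$ be the integral of the weight on sets that contain a job of the $r$-th play, and let $U_r$ be the integral of the remaining weight. By induction $V_r\ge L_k$. Job $a_*$ receives at most $U_1+V_1/g$ work in the first round and at most $U_2$ in the second. Hence $U_1+U_2\ge1-V_1/g$, and
\[\int_0^2\gamma(x(t))\,dt\ge1+(1-1/g)V_1+V_2\ge2L_{k+1}.\]
Taking $g=k=\lfloor\sqrt m\rfloor$ in \eqref{eq:L} completes the proof.
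\end{proof}

\section{Conclusions}
The speed needed to meet all deadlines online on $m$ unrelated machines is $\Theta(\log\log m)$, and under restricted assignment the same holds for the number of copies. The structure of the machines enters the smoothing lemma only through monotone sensitivity. Proposition~\ref{prop:general} shows that no comparable bound holds for arbitrary set systems.

Three questions remain. We have not determined the leading constants. We do not know whether the term $\log^*N$ in Theorem~\ref{thm:copies} can be removed for general matroids. Finally, our algorithm for unrelated machines uses extra speed, and we do not know how many unit-speed copies are needed there.

\end{document}
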